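\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\proof}{\noindent{\bf Proof. }}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\def\H{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\def\Im{{\rm Im\,}}
\def\bar{\overline}
\def\dist{{\rm dist}}
\def\<{\langle}
\def\>{\rangle}
\def\eps{\varepsilon}
\def\CC{{\mathcal C}}

\begin{document}

\title{Symplectic non-squeezing without weak continuity\\
and Hartree equations on tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Abstract. We prove Gromov's non-squeezing property, for all balls and all times, for the Hartree equation on rectangular tori of any dimension $d\ge2$ in the whole mass-subcritical range. This includes the Schr\"odinger--Poisson system in dimensions two and three. For continuous interactions the result holds on all flat tori, spheres and compact Lie groups. In general these flows are not weakly continuous. We construct $J$-complex discs by means of a fixed point theorem for maps with local circle symmetries, which forces the discs to avoid high frequencies.
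\bigskip

\tableofcontents

\section{Introduction}

Consider $\C^n$ with its standard symplectic form. By Gromov's theorem \cite{Gr}, a ball of radius $r$ has no symplectic embedding into the cylinder $\{|z_1|<R\}$ if $R<r$. For a Hamiltonian PDE, the same statement would say that the evolution cannot confine one Fourier coefficient of the solution to a disc smaller than the ball of initial data.

Kuksin \cite{Ku} proved this for flows that are compact perturbations of linear ones. Bourgain \cite{Bo2} treated the cubic Schr\"odinger equation on the circle. Later results concern the KdV and BBM equations \cite{CKSTT,Nt,Ro}, the cubic Schr\"odinger equation on $\R$ and $\R^2$ \cite{KVZ1,KVZ2}, and the mass-subcritical Hartree equation on $\R^d$ \cite{Ya}. There are also abstract criteria. Abbondandolo and Majer \cite{AM} assume that the image of the ball is convex. Sukhov and Tumanov \cite{ST2} assume that the tangent maps are bounded in a Hilbert scale, and they apply their theorem to discrete Schr\"odinger equations. Another criterion based on pseudoholomorphic curves is due to Cicmilovi\'c \cite{Ci}. Some hypothesis is necessary, since Abbondandolo \cite{Ab} has recently constructed a symplectomorphism of Hilbert space that squeezes a ball. The problem is therefore to find out which equations obey Gromov's theorem.

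For Schr\"odinger equations on compact manifolds of dimension at least two, little is known beyond short times and small balls. The only result we are aware of is Kuksin's, in which the unknown function is smoothed before it enters the nonlinearity. The difficulty comes from waves of very high frequency. On $\R^d$ such a wave quickly leaves every compact set. On the circle it only rotates the phase of the low modes. On a torus of higher dimension it creates a nonconstant potential, which acts on the low modes for all time. Gromov's theorem, applied to a truncation of the equation, gives a point outside the cylinder but says nothing about its frequencies. That point may contain a wave near the cutoff, where the truncated dynamics is wrong.

In this paper we overcome this difficulty for the Hartree equation
\begin{equation}
\label{H}
i\partial_tu+\Delta u=\big(V(t,x)+K*|u|^2\big)u .
\end{equation}
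On a rectangular torus of dimension $d\ge2$ we prove non-squeezing whenever the Fourier coefficients of $K$ are $O(|m|^{-\alpha})$ with $\alpha>d-2$. There is no restriction on the sign of $K$, the time, or the center and radius of the ball. In dimension two the nonlinearity may be $((1-\Delta)^{-\eps}|u|^2)u$ with any $\eps>0$. We do not reach the endpoint $\eps=0$, which is the cubic Schr\"odinger equation on $\T^2$.

The idea is as follows. We cut the frequency space along many nested surfaces and give each cut a coupling constant between 0 and 1. When a constant vanishes, the phase of everything beyond that cut can be rotated freely. We look for a $J$-complex disc as a fixed point, following \cite{ST1,ST2}, but we let the disc itself choose the constants: a cut is switched off when the disc has little mass at the frequencies that resonate with it. A disc with a nonzero part beyond such a cut lies on a circle of fixed points, and these circles disappear under a generic perturbation. Hence some disc has no such part. Along this disc the truncated equation is a good approximation of the true one.

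\section{Symplectic maps and Cauchy integrals}

We fix the notation and recall the tools from \cite{ST1,ST2} that we need.

\subsection{Non-squeezing maps}

Let $\H$ be a complex Hilbert space. The scalar product is linear in the first variable, and the symplectic form is $\omega(u,v)=\Im\<v,u\>$. We call a map $\Phi:\H\to\H$ {\it non-squeezing} if for every $u_*\in\H$, every unit vector $e\in\H$, every $z_*\in\C$ and all $0<R<r$ there is $u\in\H$ such that
\[
\|u-u_*\|<r,\qquad |\<\Phi(u),e\>-z_*|>R .
\]
Since $R$ can be increased slightly, a limit of non-squeezing maps, uniform on bounded sets, is non-squeezing.

\subsection{The Cauchy--Riemann equations}
\label{secCR}

Let $\psi$ be a $C^1$ symplectomorphism of a finite-dimensional Hermitian space $E$. Write $d\psi=P+Q$, where $P$ is complex linear and $Q$ is antilinea. The identity $\omega(d\psi\,h,d\psi\,ih)=\omega(h,ih)$ reads $\|Ph\|^2-\|Qh\|^2=\|h\|^2$. Hence $P$ is invertible. Since $\|P\|\le\|d\psi\|$, the antilinear operator $A=QP^{-1}$ satisfies
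\begin{equation}
\label{normA}
\|A\|\le(1-\|d\psi\|^{-2})^{1/2}<1 .
\end{equation}
It represents the almost complex structure $J=\psi_*J_{st}$.

Let $f$ be a map of class $W^{1,p}$, $p>2$, from a plane domain to $E$, and put $Z=\psi\circ f$. Then $Z_\zeta=Pf_\z eta+Qf_{\bar\zeta}$ and $Z_{\bar\zeta}=Pf_{\bar\zeta}+Qf_\zeta$, so that
\[
Z_{\bar\zeta}-AZ_\zeta=(I-A^2)Pf_{\bar\zeta}.
\]
Thus $f$ is holomorphic if and only if $Z_{\bar\zeta}=AZ_\zeta$. We will also use the formula
\begin{equation}
\label{area}
Z^*\omega=(\|Z_\zeta\|^2-\|Z_{\bar\zeta}\|^2)\,d^2\zeta ,
\end{equation}
where $d^2\zeta$ is the Lebesgue measure.

\subsection{Cauchy integrals}
\label{secCauchy}

Let $\D$ be the unit disc. Let $\triangle$ be the open triangle with vertices $\pm c$ and $ic$, where $c>0$. Its area is $c^2$. Let $\varphi:\D\to\triangle$ be the conformal map taking $\pm1,i$ to $\pm c,ic$. Then $\varphi'\in L^p(\D)$ for $p<8/3$. Denote by $\gamma_1,\gamma_2,\gamma_3$ the closed arcs of $b\D$ that $\varphi$ maps onto the sides.

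The Cauchy--Green operator $\CC:L^p(\D)\to W^{1,p}(\D)$ is complex linear and satisfies $\bar\partial\,\CC=I$. The operator $S=\partial\,\CC$ is the restriction of the Beurling transform to $\D$. Therefore $\|S\|_{L^2}\le1$ and $\limsup_{p\searrow2}\|S\|_{L^p}\le1$. We also need the operator denoted by $T_2$ in \cite{ST2}.

\begin{prop}[\cite{ST1}; see {\cite[Proposition 4.1]{ST2}}]
\label{propC}
For $2<p<8/3$ there is a bounded real linear operator $\CC_\triangle:L^p(\D)\to W^{1,p}(\D)$ with $\bar\partial\,\CC_\triangle=I$, such that every function in its range maps $\gamma_j$ into the line through $0$ parallel to $\varphi(\gamma_j)$, $j=1,2,3$. The $L^p$ norm of $S_\triangle=\partial\,\CC_\triangle$ tends to $1$ as $p\searrow2$.
\end{prop}

Let $E=\C e\oplus e^\perp$, where $\|e\|=1$. For $U=(U',U'')\in L^p(\D,E)$ put $\mathcal SU=(S_\triangle U',SU'')$. By the Marcinkiewicz--Zygmund theorem, $S$ has the same norm on Hilbert space valued functions as on scalar ones. Comparing the $l^2$ and $l^p$ norms on two summands gives
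\begin{equation}
\label{normS}
\|\mathcal S\|_{L^p(\D,E)}\le 2^{1/2-1/p}\max(\|S_\triangle\|_{L^p},\|S\|_{L^p}),
\end{equation}
as in \cite[Proposition 4.3]{ST2}. For $p>2$ the operator $\CC$ maps $L^p(\D,e^\perp)$ into the H\"older space $C^{1-2/p}(\bar\D,e^\perp)$. Its norm does not depend on $\dim E$, as one sees by applying the scalar estimate to $\<U'',\xi\>$ for unit vectors $\xi$.

\section{Main results}

Throughout, $T>0$ is arbitrary, and $V$ is a continuous real function on $[0,T]\times M$, where $M$ is the underlying manifold.

\begin{thm}
\label{ThTorus}
Let $M=\prod_{j=1}^d\R/\ell_j\Z$, $d\ge2$. Let $K$ be a real even distribution on $M$ with $|\hat K(m)|\le C(1+|m|)^{-\alpha}$, where $\alpha>d-2$. Then the map $u(0)\mapsto u(T)$ defined by \eqref{H} is non-squeezing on $L^2(M)$.
\end{thm}

The flow exists on $L^2(M)$ by Proposition \ref{propFlow} below. The theorem covers the periodic Riesz kernels $\pm|x|^{-\gamma}$ with $0<\gamma<2$, and the Schr\"odinger--Poisson system, $\hat K(m)=\pm|m|^{-2}$ for $m\ne0$, in dimensions two and three.

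For continuous kernels we need no translation invariance, and we can allow more manifolds. A {\it normal homogeneous space} is a quotient of a compact connected Lie group by a closed subgroup, with the metric induced by a bi-invariant one. All flat tori, round spheres and compact connected Lie groups are of this kind.

\begin{thm}
\label{ThHom}
Let $M$ be a normal homogeneous space, and let $K$ be a continuous real symmetric function on $M\times M$. Then the map $u(0)\mapsto u(T)$ defined by
\begin{equation}
\label{H2}
i\partial_tu+\Delta u=\Big(V(t,x)+\int_MK(x,y)|u(t,y)|^2dy\Big)u
\end{equation}
is non-squeezing on $L^2(M)$.
\end{thm}

\noindent{\bf Example.} These flows need not be weakly continuous, even up to a phase. Take $M=(\R/2\pi\Z)^2$ with normalized measure, $V=0$ and $K=2\cos x_1$. For $\delta>0$ and $N\ge1$, the solution of \eqref{H} with data $1+\delta(1+e^{ix_1})e^{iNx_2}$ has the form
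\[
f(t,x_1)+g(t,x_1)e^{i(Nx_2-N^2t)} .
\]
Here $f$ and $g$ solve the one-dimensional equation with the common potential $K*(|f|^2+|g|^2)$, so they do not depend on $N$. As $N\to\infty$, the data tend weakly to the stationary solution $1$, while the solutions tend weakly to $f$. But $\partial_tf(0)=-2i\delta^2\cos x_1$, so $f(t)$ is nonconstant for small $t>0$. By contrast, the hypotheses of \cite[Theorem 3.1]{ST2} make the map Lipschitz in a negative norm of the scale, and hence weakly continuous on the ball.
\medskip

We deduce both theorems from a result on discrete Schr\"odinger systems. Let $\Gamma$ be a countable graph. We write $k\sim l$ if the vertices $k$ and $l$ are equal or adjacent, and we assume that for each $k$ there are at most $D$ such $l$. Let $\H=\bigoplus_{k\in\Gamma}\H_k$ be an orthogonal sum of finite-dimensional spaces, with projections $\Pi_k$. Let $\Lambda$ be the operator equal to $\lambda_k\in\R$ on $\H_k$. We call $|\lambda_k-\lambda_l|$ the {\it frequency} of the edge $\{k,l\}$, and we assume the following.
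\begin{itemize}
\item[(F)] For every $L>0$, the subgraph formed by the edges of frequency at most $L$ has finite connected components.
\end{itemize}
Let $B_a$ be finitely many bounded self-adjoint operators such that $\Pi_kB_a\Pi_l=0$ unless $k\sim l$. Let $(K_{ab})$ be a real symmetric matrix, and let $V_a\in C^1[0,T]$ be real. Consider the equation
\begin{equation}
\label{DS}
i\dot u=\Lambda u+W(t,u)u,\qquad
W(t,u)=\sum_a\Big(V_a(t)+\sum_bK_{ab}\<B_bu,u\>\Big)B_a .
\end{equation}
Its Hamiltonian is $\<\Lambda u,u\>+\sum V_a\<B_au,u\>+\frac12\sum K_{ab}\<B_au,u\>\<B_bu,u\>$. The nonlinearity is Lipschitz on bounded sets and $\|u\|$ is conserved. Hence the Duhamel formula defines a flow on $\H$ for $0\le t\le T$.

\begin{thm}
\label{ThDiscrete}
If {\rm (F)} holds, then the map $u(0)\mapsto u(T)$ defined by \eqref{DS} is non-squeezing.
\end{thm}

The symplectic part of the proof is a refinement of Gromov's theorem, which tells us where the point outside the cylinder can be found. Let $E=E_0\oplus\dots\oplus E_n$ be an orthogonal decomposition of a finite-dimensional Hermitian space. For $1\le j\le n$ and $\theta\in\R$, let $g_j^\theta$ multiply $E_j\oplus\dots\oplus E_n$ by $e^{i\theta}$ and fix the other summands.

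\begin{thm}
\label{ThLoc}
Given $0<R<r$ and positive numbers $C,\kappa,\eps$, there is an integer $n$ with the following property. Let $E=E_0\oplus\dots\oplus E_n$ have any finite dimension. Let $u_*,e\in E_0$, $\|e\|=1$, and $z_*\in\C$. Let $\phi_\sigma$, $\sigma\in[0,1]^n$, be $C^1$ symplectomorphisms of $E$ such that $\phi_\sigma(u)$, $\phi_\sigma^{-1}(u)$ and $d\phi_\sigma(u)$ are continuous in $(\sigma,u)$. Let $\chi_1,\dots,\chi_n$ be complex linear operators on $E$. Suppose that
\begin{itemize}
\item[(i)] for all $\sigma$ we have $\|\phi_\sigma(u_*)\|\le C$, $|\<\phi_\sigma(u_*),e\>-z_*|\le R$, and $\|d\phi_\sigma(u)\|\le C$ for $\|u-u_*\|<r$;
\item[(ii)] if $\sigma_j=0$, then $\phi_\sigma$ commutes with $g_j^\theta$ for all $\theta$;
\item[(iii)] each $\chi_j$ preserves all the $E_k$, $\chi_je=0$, $\|\chi_j\|\le1$, and $\sum_j\|\chi_ju\|^2\le\kappa\|u\|^2$ for all $u$.
\end{itemize}
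Then there exist $\sigma$ and $u$ with $\|u-u_*\|<r$ such that
\begin{itemize}
\item[(a)] $|\<\phi_\sigma(u),e\>-z_*|>R$;
\item[(b)] for some $j$ we have $\sigma_j=0$ and $u\in E_0\oplus\dots\oplus E_{j-1}$;
\item[(c)] $\|\chi_k\phi_\sigma(u)\|\le3\eps$ for every $k$ with $\sigma_k<1$.
\end{itemize}
\end{thm}

In the application, $\sigma_k$ is the coupling across the $k$-th cut, and $\chi_k$ measures the mass that resonates with this cut. Conclusions (b) and (c) say that the point $u$ meets altered couplings only where they do little harm.

\section{Fixed points of maps with local symmetries}

It is classical that free circle orbits do not contribute to the fixed point index of an equivariant map, see \cite{IV}. We need a version in which different circles are symmetries on different open sets, as in the $F$-structures of Cheeger and Gromov \cite{CG}.

Let $X=X_0\oplus\dots\oplus X_n$ be a real Banach space in which $X_1,\dots,X_n$ are complex. Define $g_j^\theta$ as above, and let $G$ be the torus that these maps generate. Let the norm be $G$-invariant, and let $\mu_1,\dots,\mu_n$ be continuous $G$-invariant seminorms. Fix $\eps>0$. We call a map $F:X\to X$ {\it locally symmetric} if
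\[
F(g_j^\theta x)=g_j^\theta F(x)\quad\mbox{whenever}\quad\mu_j(x)<2\eps .
\]
We call $x=(x_0,\dots,x_n)$ {\it reduced} if $x_j=\dots=x_n=0$ for every $j$ with $\mu_j(x)<\eps$. The set of reduced points is closed.

\begin{prop}
\label{propFix}
If $\dim X<\infty$, then every bounded, continuous, locally symmetric map $F:X\to X$ has a reduced fixed point.
\end{prop}

\proof Convolve $F$ with a smooth $G$-invariant probability density supported near $0$. The result $F'$ is smooth and has the same bound as $F$. If the support is small, then $F'$ commutes with $g_j^\theta$ on the set $\{\mu_j<3\eps/2\}$. In the same way we obtain smooth $G$-invariant functions $c_j:X\to[0,1]$ with $c_j=0$ on $\{\mu_j\le\eps\}$ and $c_j=1$ on $\{\mu_j\ge3\eps/2\}$. For $0\le k\le l\le n$ put
\[
c_{kl}=c_{lk}=\prod_{k<j\le l}c_j ,
\]
where the empty product is $1$. Let $\beta$ be a parameter consisting of vectors $b_k\in X_k$, $0\le k\le n$, and complex linear maps $L_{kl}:X_l\to X_k$, $1\le k,l\le n$. Define $H_\beta:X\to X$ by
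\[
H_\beta(x)_0=b_0,\qquad
H_\beta(x)_k=c_{0k}(x)b_k+\sum_{l=1}^nc_{kl}(x)L_{kl}x_l\quad(k\ge1).
\]
If $c_j(x)=0$, then $c_{kl}(x)=0$ for $k<j\le l$. Hence $F_\beta=F'+H_\beta$ satisfies
\begin{equation}
\label{sym}
F_\beta(g_j^\theta x)=g_j^\theta F_\beta(x)\quad\mbox{if}\quad c_j(x)=0 .
\end{equation}
For small $\beta$ we have $\|H_\beta(x)\|\le(1+\|x\|)/2$. Then $F_\beta$ maps a fixed large ball into itself, and by Brouwer's theorem it has a fixed point there. We claim that for almost every $\beta$ all fixed points of $F_\beta$ are reduced.

Let $\mathcal P$ be a partition of $\{0,\dots,n\}$ into intervals, and let $I_0$ be the interval containing $0$. Let $\mathcal Q\subset\mathcal P$ be a subfamily containing $I_0$. Denote by $Y$ the sum of the spaces $X_k$ whose indices lie in the intervals of $\mathcal Q$, and by $\pi:X\to Y$ the projection. Let $O\subset Y$ be the open set of all $x$ such that
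\begin{itemize}
\item $c_j(x)>0$ whenever $j-1$ and $j$ lie in the same interval of $\mathcal P$;
\item every interval $I\in\mathcal Q\setminus\{I_0\}$ contains an index $l$ with $x_l\ne0$.
\end{itemize}
For fixed $x\in O$, the affine map $\beta\mapsto\pi(x-F_\beta(x))$ is onto $Y$. Indeed, for $k\in I_0$ we can prescribe the $k$-th component by varying $b_k$. For $k\in I\ne I_0$ we can prescribe it by varying $L_{kl}$, where $l\in I$ and $x_l\ne0$. These variations do not affect the other components. By the parametric form of Sard's theorem, for almost every $\beta$ the map
\begin{equation}
\label{reg}
O\ni x\mapsto\pi(x-F_\beta(x))\in Y
\end{equation}
has $0$ as a regular value, so its zeros are isolated. Take $\beta$ with this property for all of the finitely many pairs $(\mathcal P,\mathcal Q)$.

Let $x$ be a fixed point of $F_\beta$. Form $\mathcal P$ by starting a new interval at each $j$ with $c_j(x)=0$. Let $\mathcal Q$ consist of $I_0$ and the intervals on which $x$ is nonzero. Then the $G$-orbit of $x$ lies in $O$. If $\mu_j(x)<\eps$, then $c_j(x)=0$, and by \eqref{sym} all the points $g_j^\theta x$ are zeros of \eqref{reg}. Since the zeros are isolated, $g_j^\theta x=x$ for all $\theta$. This means that $x_j=\dots=x_n=0$, which proves the claim.

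Finally, let the support of the density shrink to $0$ and let $\beta\to0$. A subsequence of the reduced fixed points converges to a reduced fixed point of $F$.
$\blacksquare$

\begin{prop}
\label{propSchauder}
Let $X_0=C(\bar\D,E_0)\oplus\C$ and $X_k=C(\bar\D,E_k)$ for $k\ge1$, where the $E_k$ are finite-dimensional. Then every continuous locally symmetric map $F:X\to X$ with relatively compact image has a reduced fixed point.
\end{prop}

\proof Take partitions of unity $(\eta_\alpha)$ on $\bar\D$ with mesh tending to $0$, and points $\zeta_\alpha$ in the supports. The interpolation operators $Z\mapsto\sum_\alpha\eta_\alpha Z(\zeta_\alpha)$, extended by the identity on $\C$, give finite rank operators $\mathcal I_\nu$ on $X$. They preserve each $X_k$, commute with $G$, and tend to the identity uniformly on compact sets. Proposition \ref{propFix}, applied to $\mathcal I_\nu F$ on the range of $\mathcal I_\nu$, gives reduced points $x_\nu=\mathcal I_\nu F(x_\nu)$. A subsequence of $F(x_\nu)$ converges. The corresponding $x_\nu$ have the same limit, which is a reduced fixed point of $F$.
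$\blacksquare$

\section{Proof of Theorem \ref{ThLoc}}

We use the integral equation of \cite[Section 5]{ST2} with two changes. The components transversal to $e$ are treated with the ordinary Cauchy--Green operator, because it commutes with rotations. Also, the almost complex structure depends on the disc.

We write points of $E=\C e\oplus e^\perp$ as $Z=(z,w)$. Choose $c$ and $r_1<r$ with $\pi R^2<c^2<\pi r_1^2$. There is an area-preserving diffeomorphism $h$ of $\C$, depending only on $R$ and $c$, that maps $\{|z|\le R\}$ into $\triangle$. Put
\[
\psi_\sigma=\tilde h\circ\phi_\sigma,\qquad \tilde h(z,w)=(h(z-z_*),w),\qquad
\psi_\sigma(u_*)=(z^0_\sigma,w^0_\sigma).
\]
The maps $\psi_\sigma$ satisfy (ii), and $\chi_j\psi_\sigma=\chi_j\phi_\sigma$. By (i) we have $z^0_\sigma\in\triangle$ and $\|w^0_\sigma\|\le C$. Moreover, $\|d\psi_\sigma\|$ is bounded on the ball $\|u-u_*\|<r$ by a constant depending only on $r,R,C$.

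Let $\vartheta:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,r_1]$, and supported in $[0,r)$. Write $d\psi_\sigma(u)=P+Q$ as in Section \ref{secCR}, and define
\[
A_\sigma(Z)=\vartheta(\|u-u_*\|)\,QP^{-1},\qquad u=\psi_\sigma^{-1}(Z).
\]
This operator is continuous in $(\sigma,Z)$. By \eqref{normA} we have $\|A_\sigma(Z)\|\le a<1$, where $a$ depends only on $r,R,C$. If $\sigma_j=0$, then $g=g_j^\theta$ fixes $\psi_\sigma(u_*)$, and
\begin{equation}
\label{equivA}
A_\sigma(gZ)=gA_\sigma(Z)g^{-1}.
\end{equation}
Using \eqref{normS}, fix $2<p<8/3$, depending only on $a$, such that $a\|\mathcal S\|_{L^p}$ is at most $(1+a)/2$.

\medskip\noindent{\it The map $F$.}
Let $X=C(\bar\D,E)\oplus\C$, decomposed as in Proposition \ref{propSchauder}. For $(Z,\tau)\in X$ put
\[
\mu_j(Z)=\max_{\zeta\in\bar\D}\|\chi_jZ(\zeta)\| .
\]
By (iii) these seminorms are $G$-invariant. Define $\sigma=\sigma(Z)\in[0,1]^n$ by setting $\sigma_j=0$ if $\mu_j(Z)\le2\eps$, setting $\sigma_j=1$ if $\mu_j(Z)\ge3\eps$, and interpolating linearly in between. By the contraction principle, the equation
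\begin{equation}
\label{inteq}
U=A_{\sigma(Z)}(Z)\big(\mathcal SU+\varphi'e\big)
\end{equation}
has a unique solution $U=(U',U'')\in L^p(\D,E)$. It depends continuously on $Z$, and its norm is bounded in terms of $r,R,C$.

For $z^0\in\triangle$ and $y\in\C$, let $\Psi(z^0,y)=\varphi^{-1}(y')$, where $y'$ is the point of $[z^0,y]\cap\bar\triangle$ nearest to $y$. The map $\Psi$ is continuous. Let $\hat\tau$ be the point of $\bar\D$ nearest to $\tau$. Define $F(Z,\tau)=(\tilde z,\tilde w,\tilde\tau)$ by
\[
\tilde z=\varphi+\CC_\triangle U',\qquad
\tilde w=\CC U''-\CC U''(\hat\tau)+w^0_\sigma,\qquad
\tilde\tau=\Psi\big(z^0_\sigma,\,z^0_\sigma-\CC_\triangle U'(\hat\tau)\big).
\]
The map $F$ is continuous. By Section \ref{secCauchy},
\begin{equation}
\label{Holder}
\|(\tilde z,\tilde w)\|_{C^{1-2/p}(\bar\D,E)}\le M_1 ,
\end{equation}
where $M_1$ depends only on $r,R,C$. In particular, the image of $F$ is relatively compact. The rotations $g_j^\theta$ fix $e$ and commute with $\CC$ and $\mathcal S$. Together with \eqref{equivA}, this shows that $F$ is locally symmetric.

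By Proposition \ref{propSchauder}, $F$ has a reduced fixed point $(Z,\tau)$, where $Z=(z,w)$. From now on $\sigma=\sigma(Z)$. We have $Z_{\bar\zeta}=U$ and $Z_\zeta=\mathcal SU+\varphi'e$. Hence $Z\in W^{1,p}(\D,E)$ satisfies
\begin{equation}
\label{CR}
Z_{\bar\zeta}=A_\sigma(Z)Z_\zeta .
\end{equation}

\begin{lemma}
\label{lemDisc}
We have $\tau\in\D$, $Z(\tau)=\psi_\sigma(u_*)$, $z(b\D)\cap\triangle=\emptyset$, and $\int_\D Z^*\omega\le c^2$.
\end{lemma}

\proof We follow \cite[Lemma 5.1]{ST2}. Put $y=z^0_\sigma-\CC_\triangle U'(\tau)$. The point $\varphi(\tau)$ lies on the segment $[z^0_\sigma,y]$. If $\tau\in\gamma_j$, then by Proposition \ref{propC} this segment lies on a line that passes through an interior point of $\triangle$ and is parallel to the side $\varphi(\gamma_j)$. Such a line misses that side, a contradiction. Hence $\tau\in\D$ and $\varphi(\tau)=y$. This gives $z(\tau)=z^0_\sigma$, and clearly $w(\tau)=w^0_\sigma$.

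For $0\le s\le1$, the function $\varphi+s\,\CC_\triangle U'$ maps each $\gamma_j$ into the line containing $\varphi(\gamma_j)$. Therefore $z(b\D)$ misses $\triangle$. Moreover, off these three lines the degree of $z$ equals that of $\varphi$. By the degree formula for $W^{1,p}$ maps with $p>2$ (see \cite{FG}), the integral of the Jacobian of $z$ equals $c^2$. The component $w$ contributes $\|SU''\|_{L^2}^2-\|U''\|_{L^2}^2\le0$ to the integral of \eqref{area}.
$\blacksquare$

\medskip\noindent{\it A point outside the cylinder.}
Put $f=\psi_\sigma^{-1}\circ Z$. Let $\Omega$ be the component of the set $\{\zeta\in\D:\|f(\zeta)-u_*\|<r_1\}$ that contains $\tau$. By \eqref{CR} and Section \ref{secCR}, $f$ is holomorphic on $\Omega$. By \eqref{area} and \eqref{CR}, $Z^*\omega\ge0$ on $\D$. Hence
\[
\int_\Omega f^*\omega=\int_\Omega Z^*\omega\le c^2<\pi r_1^2 .
\]
If $\bar\Omega$ did not meet $b\D$, then $f$ would map $\Omega$ properly into the ball $\|u-u_*\|<r_1$, with $f(\tau)=u_*$. Its area would then be at least $\pi r_1^2$ by Lelong's inequality \cite{Ch}. So there is a point $\zeta_0\in\bar\Omega\cap b\D$. Put $u=f(\zeta_0)$. Then $\|u-u_*\|\le r_1<r$. Since $z(\zeta_0)\notin\triangle$, we obtain (a). If $\sigma_k<1$, then $\mu_k(Z)<3\eps$, which gives (c).

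\medskip\noindent{\it The choice of $n$.}
By \eqref{Holder} there is a finite set $\mathcal N\subset\bar\D$, depending only on $M_1,p,\eps$, such that every value of $Z$ is within $\eps/2$ of $Z(\mathcal N)$. If $\mu_j(Z)\ge\eps$, then $\|\chi_jZ(\zeta)\|\ge\eps/2$ for some $\zeta\in\mathcal N$. By (iii), this happens for at most $4\kappa M_1^2\eps^{-2}\,\#\mathcal N$ indices $j$. We take $n$ larger than this number, which depends only on $r,R,C,\kappa,\eps$.

Then $\mu_j(Z)<\eps$ for some $j$, and so $\sigma_j=0$. Since $Z$ is reduced, $Z(\zeta_0)$ is fixed by all the $g_j^\theta$. By (ii), so is $u$. This proves (b) and completes the proof of Theorem \ref{ThLoc}.

\section{Proof of Theorem \ref{ThDiscrete}}

\subsection{Cuts}

Fix a finite set $\Gamma_0\subset\Gamma$ and an integer $N\ge1$. Put $L_0=0$. Suppose that a finite set $\Gamma_j$ and a number $L_j$ have been defined. Let $L_j'$ be the largest among $L_j$ and the frequencies of the edges that have an endpoint at graph distance at most $N$ from $\Gamma_j$. Put $L_{j+1}=L_j'+3N$. Let $\Gamma_{j+1}$ consist of $\Gamma_j$ and all vertices that can be joined to it by a path of edges of frequency at most $L_{j+1}$. By (F), this set is finite.

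For $j\ge1$, the {\it $j$-th cut} is the set of edges with exactly one endpoint in $\Gamma_j$. Their frequencies lie in $(L_j,L_j']$. The intervals
\[
I_j=[L_j-N,L_j'+N],\qquad j\ge1,
\]
are pairwise disjoint and lie above $L_0'$. In particular, the cuts are disjoint, and no edge of the $k$-th cut touches $\Gamma_j$ if $k>j$.

Let $\mathcal Z_j$ be the set of endpoints of all edges of $\Gamma$ with frequency in $I_j$. This set may be infinite. Put
\[
\chi_j(k)=\max\big(0,\,1-\dist(k,\mathcal Z_j)/N\big).
\]
Then $\chi_j=1$ on $\mathcal Z_j$, $\chi_j=0$ on $\Gamma_0$, and $|\chi_j(k)-\chi_j(l)|\le1/N$ for $k\sim l$. At most $D^{N+1}$ edges have an endpoint within distance $N$ of a given vertex. Hence
\begin{equation}
\label{overlap}
\sum_j\chi_j(k)^2\le\kappa:=D^{N+1}.
\end{equation}
We also write $\chi_j$ for the operator $\sum_k\chi_j(k)\Pi_k$. Slowly varying frequency cutoffs are used for a related purpose in \cite{KVZ1,KVZ2}.

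Given a sequence $\sigma=(\sigma_j)_{j\ge1}$ in $[0,1]$, put $c_{kl}=\sigma_j$ if $\{k,l\}$ belongs to the $j$-th cut, and $c_{kl}=1$ otherwise. The operators
\[
B_a^\sigma=\sum_{k\sim l}c_{kl}\,\Pi_kB_a\Pi_l
\]
are self-adjoint, and $\|B^\sigma_a\|\le D\|B_a\|$ by Schur's test. Define $W^\sigma$ as in \eqref{DS} with $B_a^\sigma$ in place of $B_a$, and consider
\begin{equation}
\label{DSs}
i\dot u=\Lambda u+W^\sigma(t,u)u .
\end{equation}
This equation is again Hamiltonian and conserves the norm. Put $\H(\Gamma_j)=\bigoplus_{k\in\Gamma_j}\H_k$. If $\sigma_j=0$, then the $B_a^\sigma$ commute with the projection onto $\H(\Gamma_j)$. In that case the flow of \eqref{DSs} preserves $\H(\Gamma_j)$ and commutes with multiplication of its orthogonal complement by $e^{i\theta}$.

\subsection{Comparison of the flows}

The next estimate is where we use the form of the nonlinearity. The error does not grow with the number of altered cuts, because each edge can resonate with only one of them.

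\begin{prop}
\label{propComp}
For every $\rho>0$ there is a constant $C_1$, independent of $\Gamma_0,N,\sigma,\delta$, with the following property. Let $u$ solve \eqref{DSs} with $\|u\|\le\rho$. Suppose that for some $t_0\in[0,T]$ we have $\|\chi_ju(t_0)\|\le\delta$ for all $j$ with $\sigma_j<1$. Then the solution $\tilde u$ of \eqref{DS} with $\tilde u(0)=u(0)$ satisfies
\[
\|u(T)-\tilde u(T)\|\le C_1(\delta^2+1/N).
\]
\end{prop}

\proof The constants $C$ below depend only on $\rho$, $T$, $D$ and the data $B_a,K_{ab},V_a$. Put $v(t)=e^{it\Lambda}u(t)$ and $v_k=\Pi_kv$. Then $v$ is of class $C^1$ and $\|\dot v\|\le C$. The numbers
\[
y_k=\|v_k(0)\|+\int_0^T\|\dot v_k(s)\|\,ds
\]
bound both the maximum and the total variation of $v_k$. By Minkowski's inequality, $\sum_ky_k^2\le C$.

Schur's test gives $\|[\chi_j,W^\sigma]\|\le C/N$. Since $W^\sigma$ is self-adjoint and $\chi_j$ commutes with $\Lambda$, the function $\|\chi_jv(t)\|$ is Lipschitz with constant $C/N$. Therefore
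\begin{equation}
\label{quiet}
\|\chi_jv(s)\|^2\le C(\delta^2+1/N)\quad\mbox{for }0\le s\le T,\mbox{ if }\sigma_j<1 .
\end{equation}

By the Duhamel formula and Gr\"onwall's lemma, it suffices to bound, uniformly in $t$, the remainder
\[
\mathcal R(t)=\int_0^te^{is\Lambda}\big(W(s,u)-W^\sigma(s,u)\big)u\,ds .
\]
Put $\Omega_{kl}=\lambda_k-\lambda_l$. The component $\Pi_k\mathcal R(t)$ is the sum over $k'\sim k$ of the terms
\begin{equation}
\label{term1}
(1-c_{kk'})\int_0^te^{is\Omega_{kk'}}V_a(s)\,\Pi_kB_av_{k'}\,ds ,
\end{equation}
summed over $a$, and of the terms
\begin{equation}
\label{term2}
K_{ab}\sum_{l\sim l'}(1-c_{kk'}c_{ll'})\int_0^te^{is(\Omega_{kk'}+\Omega_{ll'})}\<B_bv_{l'},v_l\>\,\Pi_kB_av_{k'}\,ds ,
\end{equation}
summed over $a$ and $b$. Fix $k$ and $k'$.

The term \eqref{term1} vanishes unless $|\Omega_{kk'}|>L_1\ge N$. Integration by parts bounds it by $Cy_{k'}/N$.

In \eqref{term2}, first consider the pairs $(l,l')$ with $|\Omega_{kk'}+\Omega_{ll'}|>N$. Integration by parts bounds their total contribution by
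\[
\frac CN\,y_{k'}\sum_{l\sim l'}y_ly_{l'}\le\frac CN\,y_{k'} .
\]
Now let $|\Omega_{kk'}+\Omega_{ll'}|\le N$ and $c_{kk'}c_{ll'}\ne1$. Then one of $\{k,k'\}$ and $\{l,l'\}$ belongs to the $j$-th cut, for some $j$ with $\sigma_j<1$. It follows that both $|\Omega_{kk'}|$ and $|\Omega_{ll'}|$ lie in $I_j$. Since the intervals $I_j$ are disjoint, the index $j$ is determined by $k$ and $k'$. Moreover, $l,l'\in\mathcal Z_j$. By \eqref{quiet}, all these pairs together contribute at most
\[
Cy_{k'}\max_s\|\chi_jv(s)\|^2\le C(\delta^2+1/N)\,y_{k'} .
\]
Thus $\|\Pi_k\mathcal R(t)\|\le C(\delta^2+1/N)\sum_{k'\sim k}y_{k'}$. Squaring and summing over $k$ completes the proof.
$\blacksquare$

\subsection{End of the proof}

Let $\Phi$ be the time-$T$ map of \eqref{DS}. Suppose that for some $u_*,e,z_*$ and $R<r$ we have
\begin{equation}
\label{squeeze}
|\<\Phi(u),e\>-z_*|\le R\quad\mbox{whenever}\quad\|u-u_*\|<r .
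\end{equation}
The map $\Phi$ preserves the norm. So, after decreasing $r$ and increasing $R$ slightly, we may assume that $u_*,e\in\H(\Gamma_0)$ for a finite set $\Gamma_0$. Fix $R'$ with $R<R'<r$, and put $\rho=\|u_*\|+r$. Choose $\eps$ and $N$ such that
\[
C_1(9\eps^2+1/N)<R'-R ,
\]
and construct the cuts. On the ball of radius $\rho$, the derivative of $u\mapsto W^\sigma(t,u)u$ is bounded independently of $\sigma$. By Gr\"onwall's lemma, the derivative of the time-$T$ map of \eqref{DSs} is bounded there by a constant $C\ge\rho$ independent of $\sigma$. Let $n$ be the integer given by Theorem \ref{ThLoc} for $R',r,C,\kappa,\eps$.

Put $E=\H(\Gamma_{n+1})$, $E_0=\H(\Gamma_1)$, and $E_j=\H(\Gamma_{j+1})\ominus\H(\Gamma_j)$ for $1\le j\le n$. Extend $\sigma\in[0,1]^n$ by setting $\sigma_{n+1}=0$ and $\sigma_j=1$ for $j>n+1$. Then $E$ is invariant under \eqref{DSs}. Let $\phi_\sigma$ be the time-$T$ map on $E$. It is a symplectomorphism that depends smoothly on $\sigma$ and satisfies (ii). Condition (iii) follows from \eqref{overlap} and the vanishing of $\chi_j$ on $\Gamma_0$. Since $\chi_ju_*=0$ for all $j$, Proposition \ref{propComp} with $t_0=0$ gives $\|\phi_\sigma(u_*)-\Phi(u_*)\|<R'-R$. By \eqref{squeeze}, condition (i) holds with $R'$ in place of $R$.

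Let $\sigma$, $u$ and $j$ be given by Theorem \ref{ThLoc}. By (b), the solution of \eqref{DSs} starting at $u$ stays in $\H(\Gamma_j)$. The later cuts do not touch $\Gamma_j$. Hence the same function still solves \eqref{DSs} after we replace all $\sigma_k$ with $k>j$, including $\sigma_{n+1}$, by $1$. By (c), Proposition \ref{propComp} now applies with $t_0=T$ and $\delta=3\eps$. It gives $\|\phi_\sigma(u)-\Phi(u)\|<R'-R$. Together with (a), this yields $|\<\Phi(u),e\>-z_*|>R$, contrary to \eqref{squeeze}. The proof of Theorem \ref{ThDiscrete} is complete.

\section{Application to the Hartree equation}

Condition (F) is a qualitative form of the separation lemma of Bourgain and Granville--Spencer \cite{Bo3}. See \cite{BM} for general flat tori and \cite{BP} for homogeneous spaces. We include the short proof of the form that we need.

\begin{lemma}
\label{lemCluster}
Let $\Gamma$ be a subset of a lattice in $\R^\nu$. Fix $m_0>0$ and $\varrho\in\R^\nu$. Let $k\sim l$ mean $|k-l|\le m_0$, and let $\lambda_k=|k+\varrho|^2-|\varrho|^2$. Then {\rm (F)} holds.
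\end{lemma}

\proof Fix $L$. Consider paths of distinct vertices whose edges have frequency at most $L$. We show by induction on $s$ that such a path has at most $D_s<\infty$ vertices if its steps span a space of dimension at most $s$. Clearly $D_0=1$.

Let the steps span a space $Y$ of dimension $s$, and let the path have more than $D_{s-1}$ vertices. Each vertex $k$ of the path belongs to a subpath with $D_{s-1}+1$ vertices. By induction, the steps of this subpath span $Y$. If $m$ is such a step and $k'$ is one of its endpoints, then $2|(k'+\varrho)\cdot m|\le L+m_0^2$. Hence
\[
|(k+\varrho)\cdot m|\le L+m_0^2(D_{s-1}+1).
\]
There are only finitely many possible sets of steps. So the orthogonal projection of $k+\varrho$ onto $Y$ is bounded by a constant independent of the path. The projection onto $Y^\perp$ is the same for all vertices of the path. Therefore the path lies in a ball of bounded radius and has a bounded number of vertices. This completes the induction. A connected graph of bounded degree whose paths have bounded length is finite.
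$\blacksquare$

\medskip\noindent{\bf Proof of Theorem \ref{ThHom}.}
Let $M$ be a quotient of the compact group $\mathcal G$. We recall some standard facts, see \cite{BP}. By the Peter--Weyl theorem, $L^2(M)=\bigoplus_k\H_k$. Here $k$ runs over the dominant weights of $\mathcal G$, which form a subset of a lattice, and the $\H_k$ are the finite-dimensional isotypic components. On $\H_k$ the operator $\Lambda=-\Delta$ equals $|k+\varrho|^2-|\varrho|^2$, where $\varrho$ is half the sum of the positive roots.

Call a function {\it finite} if it lies in a finite sum of the $\H_k$. Real finite functions are dense in $C(M,\R)$. When the irreducible representation of highest weight $k$ is tensored with a fixed representation, each resulting highest weight differs from $k$ by a weight of the latter. Hence multiplication by a finite function maps $\H_k$ into $\bigoplus_{|l-k|\le m_0}\H_l$, with $m_0$ independent of $k$. On a flat torus this just says that a trigonometric polynomial shifts frequencies by a bounded amount.

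Suppose first that
\[
K(x,y)=\sum_{a,b}K_{ab}f_a(x)f_b(y),\qquad V(t,x)=\sum_aV_a(t)f_a(x),
\]
where the sums are finite, the $f_a$ are real finite functions, and $V_a\in C^1$. Then \eqref{H2} has the form \eqref{DS}, with $B_a$ the multiplication by $f_a$. By Lemma \ref{lemCluster} and Theorem \ref{ThDiscrete}, its time-$T$ map is non-squeezing. General $K$ and $V$ are uniform limits of such functions. By Gr\"onwall's lemma, the corresponding maps converge uniformly on bounded subsets of $L^2(M)$. Hence the limit is non-squeezing.
$\blacksquare$
\medskip

For singular kernels we use the following consequence of the Strichartz estimates. It is proved by standard arguments in the Appendix.

\begin{prop}
\label{propFlow}
Under the hypotheses of Theorem \ref{ThTorus}, equation \eqref{H} is well posed in $L^2(M)$ on $[0,T]$. Let $K^{(n)}$ be the part of $K$ with frequencies $|m|\le n$. Then the time-$T$ maps for $K^{(n)}$ converge to the time-$T$ map for $K$, uniformly on bounded sets.
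\end{prop}

\noindent{\bf Proof of Theorem \ref{ThTorus}.}
The kernel $K^{(n)}(x-y)$ is continuous, real and symmetric. By Theorem \ref{ThHom}, the corresponding maps are non-squeezing. By Proposition \ref{propFlow}, so is their limit.
$\blacksquare$

\section{Appendix: Proof of Proposition \ref{propFlow}}

Following Bourgain \cite{Bo1}, let $X^b$ be the space with the norm $\|e^{-it\Delta}u\|_{H^b(\R,L^2(M))}$. Let $P_Q$ be the Fourier projection onto a cube $Q$ of side $N\ge1$. For every $s>(d-2)/4$ we have
\[
\|e^{it\Delta}P_Qf\|_{L^4([0,1]\times M)}\le CN^s\|f\|_{L^2}.
\]
For cubes centered at the origin this is the Strichartz estimate of Bourgain and Demeter \cite{BD}; see also \cite{KV}. Galilean invariance gives it for all cubes. By the usual transference, $\|P_Qu\|_{L^4(\R\times M)}\le CN^s\|u\|_{X^b}$ for every $b>1/2$. The Bernstein and Sobolev inequalities give $\|P_Qu\|_{L^4}\le CN^{d/4}\|u\|_{X^{1/4}}$. Interpolating between these two bounds, we find $s$ with $d-2<4s<\alpha$ and $0<b'<1/2$ such that
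\[
\|P_Qu\|_{L^4(\R\times M)}\le CN^s\|u\|_{X^{b'}} .
\]

Let $P_{\le N}$ be the projection onto the frequencies $|m|\le N$. Tile the frequency space by cubes of side $N$. Only neighboring cubes contribute to $P_{\le N}(u_1\bar u_2)$. By the Cauchy--Schwarz inequality,
\[
\|P_{\le N}(u_1\bar u_2)\|_{L^2(\R\times M)}\le CN^{2s}\|u_1\|_{X^{b'}}\|u_2\|_{X^{b'}} .
\]
Put
\[
\|K\|_*=\sum_{N=1,2,4,\dots}N^{4s}\sup_{N\le1+|m|<2N}|\hat K(m)| .
\]
Since $4s<\alpha$, we have $\|K\|_*<\infty$ and $\|K-K^{(n)}\|_*\to0$. Decompose $K$ dyadically and apply the bilinear estimate to both $u_1\bar u_2$ and $u_3\bar u_4$. This gives
\[
\Big|\int_{\R\times M}\big(K*(u_1\bar u_2)\big)u_3\bar u_4\Big|\le C\|K\|_*\prod_{j=1}^4\|u_j\|_{X^{b'}} .
\]
By duality, the cubic term of \eqref{H} is a bounded real trilinear map from $(X^{b'})^3$ to $X^{-b'}$, of norm at most $C\|K\|_*$. After extending $V$ to a bounded function of all $t$, we also have $\|Vu\|_{X^0}\le\|V\|_\infty\|u\|_{X^0}$.

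Fix $1/2<b<1-b'$. The Duhamel operator, cut off to a time interval of length $\delta\le1$, maps $X^{-b'}$ to $X^b$ with norm $O(\delta^{1-b-b'})$, see \cite[Lemma 2.1]{GTV}. The contraction principle therefore gives a unique local solution in $X^b\subset C(\R,L^2)$. Its time of existence depends only on bounds for $\|u(0)\|_{L^2}$, $\|K\|_*$ and $\|V\|_\infty$. On bounded sets it is a Lipschitz function of $u(0)\in L^2$ and of $K$ in the norm $\|\cdot\|_*$.

The solutions for $K^{(n)}$ conserve the $L^2$ norm, hence so does their limit. We can therefore cover $[0,T]$ by a fixed number of local steps, uniformly for bounded data. This proves both statements.
$\blacksquare$

\end{document}
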